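\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathcal P}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\title[Goldman's parametrization in the Kleinian case]{Goldman's parametrization of projective structures in the Kleinian case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, by means of multi-curves, the $\CP$-structures on a closed surface whose holonomy is any given discrete and faithful representation, or any given homomorphism into the fundamental group of a fibered hyperbolic $3$-manifold.
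\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 2$, with universal cover $\wt S$ and deck group $\Gamma_g$, and let $\rho:\Gamma_g\to\mathrm{PSL}(2,\mathbb C)$ be a homomorphism. A projective structure with holonomy $\rho$ is given by a developing map, that is, a $\rho$-equivariant orientation preserving local homeomorphism $D:\wt S\to\CP$. Two such maps define the same marked structure when they differ by a $\Gamma_g$-equivariant homeomorphism of $\wt S$. The set of marked structures with holonomy $\rho$ is denoted by $\PP(\rho)$. The problem of describing it goes back to Hejhal \cite{Hej}; see also \cite[\S12.1]{GKM}.

A \textit{multi-curve} is a finite, possibly empty, disjoint union of homotopically non-trivial simple closed curves, parallel components being allowed. When $\rho$ is Fuchsian, Goldman \cite{Gol} showed that grafting the uniformizing structure gives a bijection from isotopy classes of multi-curves to $\PP(\rho)$. Calsamiglia, Deroin and Francaviglia \cite{CDF} computed compositions of graftings in these coordinates, and deduced that two multi-graftings lead from any exotic structure to any other. A quasiconformal conjugacy carries both results to quasi-Fuchsian representations.

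Less is known when there is no invariant Jordan curve. Bromberg \cite{Bro} constructed exotic structures with degenerate holonomy in his work on the density conjecture. Ito \cite{Ito} extended Goldman's theorem to the boundaries of Bers slices, where one invariant component of the domain of discontinuity survives. Baba proved that graftings produce all structures with Schottky holonomy \cite{Baba1}, and that graftings and ungraftings relate any two structures with the same purely loxodromic holonomy \cite{Baba2}. These last two results generate $\PP(\rho)$ but do not give coordinates on it. We know of no earlier parametrization of $\PP(\rho)$ for a representation whose limit set is the whole sphere.

Our first result extends Goldman's theorem to every discrete and faithful representation. The manifold $\HH^3/\rho(\Gamma_g)$ is then homeomorphic to $S\times\mathbb R$. Let $\lambda^+$ be the union of the parabolic curves and the ending laminations of its upper end (see \S\ref{ss:ends} and \S\ref{ss:construction} for conventions). Call a multi-curve \textit{admissible} if it crosses every component of $\lambda^+$ essentially and none of its components has parabolic holonomy.

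\begin{theorem}\label{t:faithful}
Let $\rho$ be discrete and faithful. There is a natural bijection $\alpha\mapsto\sigma_\alpha(\rho)$ from the set of isotopy classes of admissible multi-curves onto $\PP(\rho)$.
\end{theorem}

For instance, if $\rho$ is doubly degenerate and has no parabolics, then $\PP(\rho)$ is the set of \textit{non-empty} multi-curves. We will see (Corollary~\ref{c:limit}) that when quasi-Fuchsian groups converge to such a $\rho$, every exotic structure converges, and only the uniformizing one disappears.

The second result requires no injectivity. Let $M$ be an orientable hyperbolic $3$-manifold of finite volume that fibers over the circle. Its fundamental group acts on the circle at infinity $C$ of the fiber, preserving the lifts $\wt\lambda^\pm$ of the two invariant laminations of the monodromy. For $\eps=\pm$, call a subset of $C$ \textit{$\eps$-complete} if, for each leaf and each complementary region of $\wt\lambda^\eps$, it contains either all or none of its ideal points.

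A \textit{signed multi-curve} is a non-empty multi-curve together with a sign on each complementary region, the two sides of every curve having opposite signs. We orient it as the boundary of the positive part. If $a\subset\wt S$ is a lift of one of its components, $\gamma_a$ denotes the generator of the stabilizer of $a$ that translates $a$ forwards.

\begin{theorem}\label{t:fibered}
Let $\rho:\Gamma_g\to\pi_1(M)\subset\mathrm{PSL}(2,\mathbb C)$ be any homomorphism. Then $\PP(\rho)$ is in natural bijection with the set of isotopy classes of signed multi-curves having the following property: one can assign $\rho$-equivariantly an open interval $I_a\subset C$ to each lift $a$, in such a way that
\begin{itemize}
\item[(D1)] $\rho(\gamma_a)$ moves every point of $I_a$ forwards;
\item[(D2)] for each component $\wt W$ of the complement of the lifts, of sign $\eps$, the intervals $I_a$ with $a\subset\partial\wt W$ are pairwise disjoint and their union is $\eps$-complete.
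\end{itemize}
When such intervals exist, they are unique.
\end{theorem}

Conditions (D1) and (D2) involve only the monodromy, and not the hyperbolic metric of $M$. Virtual fibering gives the following consequence.

\begin{cor}\label{c:virtual}
Suppose that the image of $\rho$ is a non-elementary geometrically finite Kleinian group, for example a lattice. There is a finite cover $S'\to S$ such that $\PP(\rho|_{\pi_1S'})$ is parametrized as in Theorem~\ref{t:fibered}. In particular, every element of $\PP(\rho)$ is determined by a signed multi-curve on $S'$.
\end{cor}

These results can also be read inside the $3$-manifold. By a theorem of Labourie \cite{Lab}, for $0<k<1$ the set $\PP(\rho)$ is in bijection with the $\rho$-equivariant immersed surfaces of constant extrinsic curvature $k$ in $\HH^3$, oriented by their outward normal. Theorem~\ref{t:faithful} thus lists the closed $\pi_1$-injective surfaces of this kind in any complete orientable hyperbolic $3$-manifold, and Theorem~\ref{t:fibered} lists all the closed ones in a fibered manifold. Nothing is claimed here about non-discrete holonomy.

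Cutting a structure along the preimage of an invariant circle is Goldman's method. We apply it to the invariant curves, often sphere-filling, of Cannon and Thurston \cite{CT} and Mj \cite{Mj1,Mj2,Mj3}. As in \cite{CT}, such a curve presents $\CP$ as the quotient of a sphere with an invariant equator. The new point is that projective structures can be pulled back to that sphere, and that one can say exactly which structures arise in this way. In the fibered case the hemispheres carry no invariant hyperbolic metric, and Goldman's completeness argument is replaced by an argument about two invariant trees. These trees are closely related to the zippers of Calegari and Loukidou \cite{CL}.

\section{Collapses}

In this section we show how structures are transported along a semi-conjugacy between two actions on the sphere.

\subsection{Definition}\label{ss:def}
Let $Z$ be an oriented topological $2$-sphere. A continuous surjection $\Phi:Z\to\CP$ is \textit{monotone} if its fibers are connected. The preimage of any connected set is then connected. Hence the preimage of an open round disc is connected with connected complement, so it is an open disc. It follows that each fiber is \textit{cellular}: it is the intersection of a sequence of open discs, each relatively compact in the previous one. We use the following classical theorem of Moore and Youngs, see \cite[\S25]{Dav}.

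\begin{theorem}\label{t:moore}
A continuous surjection between closed surfaces whose fibers are cellular is a uniform limit of homeomorphisms. In particular it is homotopic to a homeomorphism.
\end{theorem}

So a monotone map has degree $\pm1$. Suppose that $\Gamma_g$ acts on $Z$ by orientation preserving homeomorphisms, and on $\CP$ through $\rho$. A \textit{collapse} is an equivariant monotone map $\Phi:Z\to\CP$ of degree $+1$. We fix one for the rest of the section.

\subsection{Saturated structures}
A \textit{$Z$-structure} is an equivariant orientation preserving local homeomorphism $E:\wt S\to Z$, considered up to equivariant homeomorphisms of $\wt S$. It is \textit{saturated} if, for every fiber $K$ of $\Phi$, all the connected components of $E^{-1}(K)$ are compact. These components will be called \textit{lifted fibers}.

\begin{lemma}\label{l:sheet}
Let $E$ be saturated and let $L$ be a lifted fiber over $w\in\CP$. If $B$ is a small enough open round disc centered at $w$, then $E$ maps the component of $(\Phi\circ E)^{-1}(B)$ containing $L$ homeomorphically onto $\Phi^{-1}(B)$.
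\end{lemma}

\begin{proof}
Put $F=(\Phi\circ E)^{-1}(w)$. Being a compact component of the locally compact space $F$, the set $L$ lies in a compact relatively open subset of $F$. So $L$ has a compact neighborhood $N$ in $\wt S$ whose frontier misses $F$. Take $B$ disjoint from the image of this frontier under $\Phi\circ E$. Then $N\cap(\Phi\circ E)^{-1}(B)$ is open and closed in $(\Phi\circ E)^{-1}(B)$, and $E$ maps it to $\Phi^{-1}(B)$ by a proper local homeomorphism. This is a covering of a disc, hence a trivial one.
\end{proof}

\subsection{Pulling back projective structures}\label{ss:pullback}
Let $\sigma\in\PP(\rho)$ have developing map $D$. Consider
\[ Y=\{(x,z)\in\wt S\times Z : D(x)=\Phi(z)\} \]
with the diagonal action of $\Gamma_g$ and the projections $p:Y\to\wt S$ and $E:Y\to Z$. If $D$ maps an open set $O$ homeomorphically onto a round disc $B$, then $E$ maps $p^{-1}(O)$ homeomorphically onto $\Phi^{-1}(B)$, and in these charts $p$ becomes $\Phi$. Therefore $Y$ is a surface and $E$ is a local homeomorphism, which we use to orient $Y$. The map $p$ is proper, so the action on $Y$ is free, properly discontinuous and cocompact.

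The induced map $Y/\Gamma_g\to S$ has degree one and cellular fibers. By Theorem~\ref{t:moore} it is homotopic to an orientation preserving homeomorphism. Lifting the homotopy identifies $Y$ equivariantly with $\wt S$. Thus $E$ defines a $Z$-structure, which we denote by $\Phi^*\sigma$.

\begin{prop}\label{p:transfer}
The map $\sigma\mapsto\Phi^*\sigma$ is a bijection from $\PP(\rho)$ onto the set of saturated $Z$-structures.
\end{prop}

\begin{proof}
In $Y$ we have $E^{-1}(\Phi^{-1}(w))=D^{-1}(w)\times\Phi^{-1}(w)$, and $D^{-1}(w)$ is discrete. So $\Phi^*\sigma$ is saturated, and its lifted fibers are the fibers of $p$. Since $p$ is a quotient map, $\sigma$ is recovered from $\Phi^*\sigma$ by shrinking every lifted fiber to a point. This proves injectivity.

Conversely, let $E:\wt S\to Z$ be saturated. Let $p:\wt S\to X$ be the quotient by the lifted fibers, and $D:X\to\CP$ the map induced by $\Phi\circ E$. A component $V$ as in Lemma~\ref{l:sheet} is an open union of lifted fibers. The map $D$ sends $p(V)$ homeomorphically onto $B$, and in these charts $p$ becomes $\Phi$. Two distinct lifted fibers over the same point lie in disjoint sets $V$, so $X$ is Hausdorff. Hence $X$ is a surface, $D$ is a $\rho$-equivariant local homeomorphism, and $p$ is proper with cellular fibers.

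The action of $\Gamma_g$ on $X$ is therefore properly discontinuous and cocompact, and it is free because $\Gamma_g$ has no torsion. As before, Theorem~\ref{t:moore} identifies $X$ with $\wt S$, respecting the actions and the orientations. So $D$ defines some $\sigma\in\PP(\rho)$. The same charts show that $(p,E)$ is an equivariant homeomorphism from $\wt S$ onto the fiber product of $D$ and $\Phi$. Thus $E$ represents $\Phi^*\sigma$.
\end{proof}

\section{Faithful case: construction of the collapse}

Throughout this section $\rho$ is discrete and faithful. We fix a Fuchsian representation $\rho_0$ and identify $S$, as an oriented surface, with $\HH^+/\rho_0(\Gamma_g)$. The sphere $Z$ will be $\HH^+\cup\RP\cup\HH^-$ with the action given by $\rho_0$. The $Z$-structures are then the elements of $\PP(\rho_0)$.

\subsection{Goldman's parametrization}\label{ss:goldman}
By \cite{Gol}, every element of $\PP(\rho_0)$ is the grafting $\Gr_\alpha$ of the uniformizing structure along a multi-curve $\alpha$, unique up to isotopy. Let $E$ be the developing map of $\Gr_\alpha$. The components of $E^{-1}(\overline{\HH^+})$ and of $E^{-1}(\overline{\HH^-})$ are called the positive and the negative \textit{pieces}. The pieces of a given sign form a locally finite family of disjoint closed sets.

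The structure $\Gr_\alpha$ is built by inserting a slit sphere along each lift of a component of $\alpha$. So its pieces are the following.
\begin{itemize}
\item There is one positive piece for each component $\wt W$ of the complement of the lifts. It is mapped homeomorphically onto $\overline{\HH^+}\setminus\Lambda(\wt W)$, where $\Lambda(\wt W)\subset\RP$ is the limit set of the stabilizer of $\wt W$.
\item There is one negative piece for each lift $a$. It is mapped homeomorphically onto $\overline{\HH^-}$ minus the two endpoints of $a$.
\end{itemize}
In particular $E^{-1}(\RP)/\Gamma_g$ consists of two copies of each component of $\alpha$.

\subsection{End invariants and blocks}\label{ss:ends}
We recall the end invariants of $\rho$, which are due to Thurston and Bonahon; see \cite{Bon} and \cite[\S2]{Min}. Each of the two ends $\eps=\pm$ of $\HH^3/\rho(\Gamma_g)$ determines a system $P^\eps$ of disjoint simple closed geodesics of $S$. The powers of these curves are exactly the elements with parabolic holonomy. A component $R$ of $S\setminus P^\eps$ is of one of two kinds. If it is \textit{geometrically finite}, it is identified with a component of $\Omega/\rho(\Gamma_g)$, where $\Omega$ is the domain of discontinuity, and every component of $\Omega/\rho(\Gamma_g)$ occurs exactly once in this way. Otherwise $R$ carries an ending lamination, which is minimal and fills $R$. Its complementary regions in $R$ are ideal polygons, and crowns around the boundary curves. We let $\lambda^\eps$ be the union of $P^\eps$ and these ending laminations. The laminations $\lambda^+$ and $\lambda^-$ have no common component.

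Draw the lift of $\lambda^+$ in $\HH^+$ and the mirror image of the lift of $\lambda^-$ in $\HH^-$. A \textit{block} of sign $\eps$ is the closure in $\overline{\HH^\eps}$ of one of the following sets:
\begin{itemize}
\item a lift of a curve of $P^\eps$, together with the lifts of crowns adjacent to it, if any;
\item a lift of a complementary ideal polygon of an ending lamination;
\item a leaf not contained in a block of the two preceding types.
\end{itemize}
A block is the convex hull of its ideal points, and each of these is an endpoint of a leaf.

Distinct blocks are disjoint. Indeed, a leaf of an ending lamination borders at most one complementary region. Moreover, two leaves with a common endpoint accumulate on the same minimal lamination of $S$. So they have the same sign, and they are then consecutive sides of a complementary region \cite[Chapter 4]{CB}.

The main external input of this section is the following theorem.

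\begin{theorem}[Cannon--Thurston map]\label{t:CT}
There is a continuous map $c:\RP\to\CP$, equivariant for $\rho_0$ and $\rho$, whose image is the limit set of $\rho(\Gamma_g)$. If the orbit of a point of $\HH^+$ under a sequence $\rho_0(\gamma_n)$ tends to $\xi\in\RP$, then the orbit of a point of $\HH^3$ under $\rho(\gamma_n)$ tends to $c(\xi)$. Two distinct points of $\RP$ have the same image if and only if they belong to the same block.
\end{theorem}

This is due to Floyd \cite{Flo} for geometrically finite groups, to Cannon and Thurston \cite{CT} for fiber groups, and to Mj \cite{Mj1,Mj2,Mj3} in general. For the case where accidental parabolics and degenerate ends occur together, see also \cite{Mj4,MO}.

\subsection{Construction of the collapse}\label{ss:construction}
Let $A\subset Z$ be the union of $\RP$ and all the blocks. Its complement is the union of the lifts of the geometrically finite components $R$, each drawn in its own half-plane. Define $\Phi:Z\to\CP$ as follows. On $\RP$ it is $c$. On each block it is the constant value taken by $c$ on the ideal points. On $Z\setminus A$ it is an equivariant homeomorphism onto $\Omega$, obtained by lifting marking homeomorphisms from the surfaces $R$ to the components of $\Omega/\rho(\Gamma_g)$.

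\begin{lemma}\label{l:continuity}
The map $\Phi$ is continuous.
\end{lemma}

\begin{proof}
Let $z_n\to z$ with $z\in A$. We may pass to subsequences freely.

Suppose first that $z_n\in A$. If $z\in\RP$, then either $z_n\in\RP$ or $z_n$ lies in the convex hull of the ideal points of its block. In both cases $\Phi(z_n)=c(\xi_n)$ for some $\xi_n\to z$, and we conclude by continuity of $c$. If $z\notin\RP$, we may assume that $z_n$ is not in the block of $z$. The geodesic segment from $z_n$ to $z$ then meets a leaf of the block of $z_n$. These leaves converge to a leaf through $z$, and we conclude again by continuity of $c$.

Suppose now that all the $z_n$ project to the same geometrically finite component $R$. If the projections stay in a compact subset of $R$, then $z\in\RP$ and $z_n=\rho_0(\gamma_n)k_n$, with $k_n$ in a compact subset of $Z\setminus A$. By Theorem~\ref{t:CT}, $\rho(\gamma_n)$ tends to the constant $c(z)$ uniformly on compact subsets of $\Omega$. So $\Phi(z_n)\to c(z)$.

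Otherwise the projections tend to one end of $R$. Then $z_n$ is at a hyperbolic distance tending to $0$ from a point $z'_n$ on the adjacent lift of a curve of $P^\eps$. We have $z'_n\to z$, so $\Phi(z'_n)\to\Phi(z)$ by the first case. It remains to see that the spherical distance between $\Phi(z_n)$ and $\Phi(z'_n)$ tends to $0$.

Choose a coordinate $u$ in which the parabolic element of this end is $u\mapsto u+1$, and the neighborhoods of the puncture lift to the half-planes $\{\operatorname{Im}u>t\}\subset\Omega$, $t\geq t_0$. For suitable $\gamma_n$ and $t_n\to\infty$, both $\Phi(z_n)$ and $\Phi(z'_n)$ lie in the image under $\rho(\gamma_n)$ of $\{\operatorname{Im}u>t_n\}\cup\{\infty\}$. Fix a point $o$ in the convex hull of the limit set. In the upper half-space, its orbit lies above $\{\operatorname{Im}u\leq t_0\}$. The orbit also has bounded height, since the displacement of $u\mapsto u+1$ is bounded below on it. So the visual diameter of $\{\operatorname{Im}u>t_n\}$ seen from $\rho(\gamma_n)^{-1}o$ tends to $0$, as required.
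\end{proof}

The map $\Phi$ is equivariant and onto. By Theorem~\ref{t:CT}, \textit{each of its fibers is a block or a single point}. It is therefore monotone, and has degree $\pm1$. Exchanging the names of the two ends composes $\Phi$ with complex conjugation. We name the ends so that the degree is $+1$, which makes $\Phi$ a collapse.

When $\Omega\neq\emptyset$ this is the usual convention, in which the conformal boundary of the upper end has the orientation of $S$. When $\Omega=\emptyset$ we take it as the definition of the upper end.

\subsection{Computation of the saturated structures}

\begin{prop}\label{p:admissible}
The structure $\Gr_\alpha$ is saturated if and only if $\alpha$ is admissible.
\end{prop}

\begin{proof}
Suppose that $\alpha$ is not admissible. Either it fails to cross some component of $\lambda^+$, or one of its components is isotopic to a curve of $P^-$. In the first case, some leaf $\ell\subset\HH^+$ has both endpoints in one of the sets $\Lambda(\wt W)$. In the second, some leaf $\ell\subset\HH^-$ has the same endpoints as a lift of a component of $\alpha$. By \S\ref{ss:goldman}, the preimage of $\ell$ in the corresponding piece is closed, connected and not compact. As $\ell$ lies in a fiber of $\Phi$, the structure is not saturated.

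Suppose that $\alpha$ is admissible. The preimage of a point under $E$ is discrete, so we only have to consider fibers $K$ that are blocks. The set $E^{-1}(K)$ is contained in the pieces having the sign of $K$. We claim that $K$ lies in the image of each of these pieces. The components of $E^{-1}(K)$ are then copies of $K$, one in each piece, and are compact.

Let $\xi$ be an ideal point of $K$, and hence the endpoint of a half-leaf. Suppose that $K$ is positive. The projection of the half-leaf is dense in a component of $\lambda^+$, and this component is crossed by $\alpha$. So the half-leaf crosses infinitely many lifts of components of $\alpha$. These lifts cut off nested intervals of $\RP$ that shrink to $\xi$. A set $\Lambda(\wt W)$ has at least two points and lies on one side of every lift, so it cannot contain $\xi$.

Suppose that $K$ is negative. If $\xi$ were an endpoint of a lift of a component of $\alpha$, the half-leaf would accumulate on the corresponding closed geodesic. This geodesic would be a leaf of $\lambda^-$ and would have parabolic holonomy, which is excluded. The claim now follows from \S\ref{ss:goldman}.
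\end{proof}

We can now prove Theorem~\ref{t:faithful}. By Goldman's theorem and Proposition~\ref{p:admissible}, the saturated $Z$-structures are the $\Gr_\alpha$ with $\alpha$ admissible, and distinct isotopy classes give distinct structures. By Proposition~\ref{p:transfer}, the relation $\Phi^*\sigma_\alpha(\rho)=\Gr_\alpha$ defines the required bijection.\qed

\begin{rem}\label{r:intrinsic}
The bijection does not depend on the choices made in \S\ref{ss:construction}. Indeed, if $D$ develops $\sigma_\alpha(\rho)$, then the quotient by $\Gamma_g$ of
\[ L(D,c)=\{(x,\xi)\in\wt S\times\RP : D(x)=c(\xi)\} \]
is a finite union of circles, and their homotopy classes in $S$ are those of the components of $\alpha$, each counted twice.

If $\lambda^+$ is empty, $\Phi$ maps $\HH^+$ homeomorphically onto an invariant component of $\Omega$, and the slit spheres inserted by a grafting pull back to slit spheres. In that case $\sigma_\alpha(\rho)$ is the usual grafting along $\alpha$ of the structure uniformized by this component.
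\end{rem}

\subsection{Limits of graftings}

\begin{cor}\label{c:limit}
Suppose that $\rho$ has no parabolics, and let $\rho_n$ be quasi-Fuchsian representations converging to $\rho$. For every non-empty multi-curve $\alpha$, the graftings $\sigma_\alpha(\rho_n)$ converge to $\sigma_\alpha(\rho)$.
\end{cor}

\begin{proof}
Since there are no parabolics, $\lambda^+$ is empty or fills $S$, so $\alpha$ is admissible. For the same reason the convergence $\rho_n\to\rho$ is strong \cite{Can}. By a theorem of Mj and Series \cite{MS}, the Cannon--Thurston maps $c_n$ of $\rho_n$ then converge uniformly to $c$.

Let $D$ be a smooth developing map of $\sigma_\alpha(\rho)$. The holonomy map is a local homeomorphism \cite{Hej}, so for large $n$ there are $\rho_n$-equivariant developing maps $D_n$ converging to $D$ in the $C^1$ topology on compact sets. Each $D_n$ develops some $\sigma_{\alpha_n}(\rho_n)$, and we must show that $\alpha_n=\alpha$ for large $n$.

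Fix a small $\delta>0$. For large $n$ and every $(x,\xi)\in L(D,c)$, there is exactly one $x'$ at hyperbolic distance less than $\delta$ from $x$ such that $(x',\xi)\in L(D_n,c_n)$. This follows from the inverse function theorem when $x$ lies in a compact fundamental set, and from equivariance in general. The same holds with the roles of the two sets exchanged. We obtain an equivariant homeomorphism from $L(D,c)$ to $L(D_n,c_n)$. Corresponding components have the same stabilizers, so $\alpha_n=\alpha$ by Remark~\ref{r:intrinsic}.
\end{proof}

\section{Fibered case: signed multi-curves}

In this section we prove Theorem~\ref{t:fibered} and Corollary~\ref{c:virtual}. We first isolate the properties of the collapse that are needed.

\subsection{Peano models}\label{ss:peano}
Let $\Phi:Z\to\CP$ be a collapse. Suppose that $Z$ is the union of two invariant closed discs $Z^+$ and $Z^-$ meeting along their boundary $C$, which we orient as the boundary of $Z^+$. An \textit{$\eps$-class} is a connected component of a fiber of $\Phi|_{Z^\eps}$. We call $\Phi$ a \textit{Peano model} of $\rho$ if
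\begin{itemize}
\item[(P1)] every fiber of $\Phi$ meets $C$;
\item[(P2)] every fiber is either contained in one of the two discs, or is the union of a $+$-class and a $-$-class having exactly one common point.
\end{itemize}
Every class then meets $C$. A subset $J\subset C$ is \textit{$\eps$-complete} if it contains $K\cap C$ for every $\eps$-class $K$ that it meets. A \textit{diagram} is a signed multi-curve together with an equivariant family of open intervals $I_a\subset C$ satisfying (D1) and (D2), for the given action of $\Gamma_g$ on $C$. Diagrams are considered up to isotopy, that is, up to equivariant homeomorphisms of $\wt S$.

We fix a Peano model until \S\ref{ss:end}.

\subsection{The two dendrites}
Let $q:Z^\eps\to T^\eps$ be the quotient by the $\eps$-classes. It is the monotone factor of $\Phi|_{Z^\eps}$, so $T^\eps$ is a locally connected metrizable continuum \cite[Chapter XIII]{Nad}. The group $\Gamma_g$ acts on $T^\eps$, and $\Phi$ induces an equivariant map $T^\eps\to\CP$.

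\begin{lemma}\label{l:dendrite}
The space $T^\eps$ is a dendrite, that is, it contains no simple closed curve. Every locally injective path in $T^\eps$ is injective.
\end{lemma}

\begin{proof}
Suppose that $\Theta\subset T^\eps$ is a simple closed curve, and let $F=q^{-1}(\Theta)$. Each point of $Z^\eps\setminus F$ is joined to $C$ by a class disjoint from $F$, and the interior of $Z^{-\eps}$ misses $F$. So $Z\setminus F$ is connected. By Alexander duality, the map $q:F\to\Theta\simeq\mathbb R/\mathbb Z$ lifts to a continuous real function on $F$. This function is constant on each class, since classes are connected. It descends to a continuous lift of the identity of $\mathbb R/\mathbb Z$, which is absurd.

In a dendrite the intersection of two arcs is connected. Hence a concatenation of two arcs that is injective near the junction is an arc. The second assertion follows by subdividing the path into arcs.
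\end{proof}

We will use two standard properties of a dendrite $T$, see \cite[Chapter X]{Nad}. First, the diameters of a sequence of pairwise disjoint subcontinua tend to $0$. Second, for each subcontinuum $T'$ there is a retraction $T\to T'$, sending $t$ to the first point of $T'$ on any arc from $t$ to $T'$, and this retraction is locally constant outside $T'$.

\subsection{From structures to diagrams}
Let $E$ be a saturated $Z$-structure. As before, a \textit{piece} of sign $\eps$ is a component of $E^{-1}(Z^\eps)$. It is a surface with boundary, on which $E$ is a local homeomorphism to $Z^\eps$.

\begin{lemma}\label{l:embed}
The map $E$ sends each piece $\wt W$ of sign $\eps$ homeomorphically onto an open subset of $Z^\eps$ which is a union of classes.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:sheet}, each lifted fiber is mapped homeomorphically onto a fiber. So $\wt W$ is partitioned into \textit{lifted classes}, each mapped homeomorphically onto a class. It remains to prove that $E|_{\wt W}$ is injective.

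Let $X$ be the quotient of $\wt W$ by the lifted classes and $e:X\to T^\eps$ the induced map. If $V$ is a component as in Lemma~\ref{l:sheet}, then $V\cap\wt W$ is an open union of lifted classes on which $E$ is injective. Hence $e$ is locally injective. Two distinct lifted classes over the same class lie in disjoint sets $V$, and $T^\eps$ is Hausdorff, so $X$ is Hausdorff. Being path connected, $X$ is then arcwise connected. By Lemma~\ref{l:dendrite}, $e$ is injective on every arc. So $e$ is injective, and so is $E|_{\wt W}$.
\end{proof}

The set $E^{-1}(C)$ projects to a closed $1$-submanifold $\alpha$ of $S$, which is non-empty by (P1). None of its components is homotopically trivial. Otherwise some lift would be a circle, and would be mapped onto $C$. Since every class meets $C$, Lemma~\ref{l:embed} would then show that the two adjacent pieces are closed discs, and $\wt S$ would be a sphere.

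Thus $\alpha$, with the signs of the pieces, is a signed multi-curve. By Lemma~\ref{l:embed}, each lift $a$ is mapped homeomorphically onto an open interval $I_a=E(a)$. Condition (D1) holds because $E$ is equivariant and preserves orientation. Condition (D2) is again Lemma~\ref{l:embed}. We have associated a diagram to $E$.

\subsection{From diagrams to structures}\label{ss:realize}
Given a diagram, let $\wt W$ be the closure of a component of the complement of the lifts. Let $\eps$ be its sign, $H$ its stabilizer, and $W=\wt W/H$. Put $J=\bigcup_{a\subset\partial\wt W}I_a$, and let $U(\wt W)$ be the union of the $\eps$-classes that meet $J$.

\begin{prop}\label{p:diagrams}
Every diagram is associated to exactly one saturated $Z$-structure.
\end{prop}

\begin{proof}
Suppose that $E_1$ and $E_2$ have the same diagram. Every class meets $C$, so by Lemma~\ref{l:embed} both maps send each $\wt W$ homeomorphically onto $U(\wt W)$. The maps $(E_2|_{\wt W})^{-1}\circ E_1|_{\wt W}$ preserve every boundary line and agree along it. They define an equivariant homeomorphism of $\wt S$, which proves uniqueness.

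For existence, start from a diagram. By (D1) we can choose an equivariant map $\varphi$ from the union of the lifts to $C$ that restricts to an orientation preserving homeomorphism $a\to I_a$ for each $a$. We claim that, for every $\wt W$, the map $\varphi|_{\partial\wt W}$ extends to an $H$-equivariant orientation preserving homeomorphism from $\wt W$ onto $U=U(\wt W)$.

By (D2), $\varphi$ identifies $\partial\wt W$ with $J$. So $H$ acts properly discontinuously and cocompactly on $J$. Since $J$ is $\eps$-complete, we have $U\cap C=J$, and the set $O=q(J)=T^\eps\setminus q(C\setminus J)$ is open. Hence $U=q^{-1}(O)$ is open in $Z^\eps$. The maps $q:J\to O$ and $q:U\to O$ are proper, surjective and equivariant. Therefore $H$ acts properly discontinuously and cocompactly on $O$ and on $U$, and freely because it has no torsion. Thus $W'=U/H$ is a compact oriented surface, and $\varphi$ identifies $\partial W$ with $\partial W'$, preserving the boundary orientations.

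Each component of $U$ meets $C$, and it is simply connected. Indeed, a Jordan curve in the interior of $U$ bounds a disc in the interior of $Z^\eps$. A class that meets this disc must meet the curve in order to reach $C$, so the disc is contained in $U$.

As $\wt W$ is contractible, the inverse of $\varphi:\partial\wt W\to J$ extends to an equivariant map $U\to\wt W$. It descends to a map $f:W'\to W$, which is injective on the fundamental group of each component. Let $W''$ be a component of $W'$. The degree of $f:(W'',\partial W'')\to(W,\partial W)$ can be computed over any boundary circle of $W$. It is $1$ over the circles of $f(\partial W'')$, which is non-empty, and $0$ over the others. So there are no others, $W'$ is connected, and $f$ has degree one.

A map of degree one is onto on fundamental groups. Hence $f$ is a homotopy equivalence that restricts to a homeomorphism of the boundaries. By Nielsen's theorem \cite[Theorem 13.1]{Hem}, it is homotopic to a homeomorphism relative to the boundary. A lift of the inverse of this homeomorphism proves the claim.

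Choose such an extension for one $\wt W$ in each orbit, and spread it by equivariance. This gives a map $E:\wt S\to Z$. It is a local homeomorphism also along the lifts $a$, because the two sides of $a$ are sent to different discs.

It remains to check that $E$ is saturated. The preimage of an $\eps$-class is a locally finite disjoint union of copies of it, at most one in each piece of sign $\eps$. This settles the fibers contained in one disc. By (P2), any other fiber is the union of two classes $K^+$ and $K^-$ with a single common point. Each copy of $K^+$ then meets exactly one copy of $K^-$, and conversely. So the components of the preimage are compact in this case too.
\end{proof}

\subsection{Uniqueness of the intervals}

\begin{lemma}\label{l:unique}
Two diagrams with the same signed multi-curve are equal.
\end{lemma}

\begin{proof}
Fix $\wt W$, with sign $\eps$ and stabilizer $H$. Let $U_1,U_2$ be the two corresponding sets $U(\wt W)$, and put $O_i=q(U_i)$. By the preceding proof, $O_i$ is a connected open subset of $T^\eps$ on which $H$ acts freely, properly discontinuously and cocompactly.

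\textit{If $O_1$ and $O_2$ meet, they are equal.} Let $s\in O_1\cap O_2$, and suppose that $O_2$ contains a point $t$ of the frontier of $O_1$. Choose a continuum $Q\subset O_1$ that contains $s$ and whose translates cover $O_1$. Write $t=\lim h_nt_n$, with $h_n\in H$ and $t_n\in Q$. Since $t\notin O_1$, the $h_n$ leave every finite set, and along a subsequence the continua $h_nQ$ are pairwise disjoint. Their diameters tend to $0$, so $h_ns\to t$. This contradicts proper discontinuity on $O_2$. As $O_2$ is connected, we get $O_2\subset O_1$, and equality follows by symmetry.

\textit{If $W$ is not an annulus, then $O_1$ and $O_2$ meet.} Otherwise $O_1$ misses the closure of $O_2$. The retraction onto this closure is $H$-equivariant and constant on $O_1$. So $H$ fixes a point of $T^\eps$, and $\rho(H)$ fixes a point of $\CP$. Thus $\rho(H)$ is solvable. Since $H$ is free and not abelian, some $h\neq1$ in $H$ has $\rho(h)=1$. We show that this is impossible. The set $h^nI_a$ has the same image under $\Phi$ for all $n$, for every $a\subset\partial\wt W$. Choose $a$ not preserved by any non-trivial power of $h$. The intervals $h^nI_a$ are then disjoint, so their diameters tend to $0$, and $\Phi$ is constant on $I_a$. The line $a$ would thus lie in a lifted fiber, which is compact. This is a contradiction.

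So $U_1=U_2$ whenever $W$ is not an annulus. In that case $I_a$ is the only component of $U_i\cap C$ preserved by $\gamma_a$, and the two diagrams agree on $\partial\wt W$. If $W$ is an annulus and the diagrams agree on one boundary line of $\wt W$, then $O_1$ meets $O_2$. Hence $U_1=U_2$, and the diagrams agree on the other line as well. Since $S$ is connected and $\chi(S)<0$, they agree everywhere.
\end{proof}

Propositions~\ref{p:transfer} and~\ref{p:diagrams} and Lemma~\ref{l:unique} together give the following.

\begin{cor}\label{c:peano}
If $\rho$ has a Peano model, then $\PP(\rho)$ is in bijection with the set of isotopy classes of signed multi-curves that underlie a diagram, and this diagram is unique.
\end{cor}

\subsection{End of the proofs}\label{ss:end}
To prove Theorem~\ref{t:fibered} it remains to exhibit a Peano model, which is the one of Cannon and Thurston. Give the fiber $\Sigma$ of $M$ a complete hyperbolic metric of finite area. Let $Z^\pm$ be two copies of $\wt\Sigma\cup C$, glued along $C$. For each sign $\eps$, represent the monodromy by a homeomorphism that preserves the geodesic lamination $\lambda^\eps$ and is isometric near the cusps \cite{CB}. The lifts of its powers define an action of $\pi_1(M)$ on $Z^\eps$, and the two actions agree on $C$.

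The blocks of sign $\eps$ are now the closures in $Z^\eps$ of the complementary regions of $\wt\lambda^\eps$ and of the leaves bordering none of them. Distinct blocks are disjoint, except that at each parabolic fixed point of $\pi_1(\Sigma)$ one positive block and one negative block meet, in that point only. By \cite{CT} if $M$ is closed, and by Bowditch \cite{Bow} otherwise, there is a continuous $\pi_1(\Sigma)$-equivariant surjection $c:C\to\CP$ whose identifications are exactly those generated by the blocks. It is equivariant under all of $\pi_1(M)$, as one checks on the dense set of attracting fixed points of hyperbolic elements of $\pi_1(\Sigma)$.

Extend $c$ to a map $\Phi:Z\to\CP$ that is constant on each block. It is continuous by the first case in the proof of Lemma~\ref{l:continuity}. It is monotone and satisfies (P1) and (P2). Orient $Z^+$ like $\wt\Sigma$, and name the two laminations so that $\Phi$ has degree $+1$. The $\eps$-classes are the blocks of sign $\eps$ and the remaining points of $C$, so the two definitions of $\eps$-completeness agree. Letting $\Gamma_g$ act through $\rho$, we obtain a Peano model of $\rho$. Theorem~\ref{t:fibered} follows from Corollary~\ref{c:peano}.\qed

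\medskip

We finally prove Corollary~\ref{c:virtual}. Let $G$ be a torsion free subgroup of finite index in $\rho(\Gamma_g)$. By a theorem of Brooks \cite{Brk}, some quasiconformal homeomorphism $h$ of $\CP$ conjugates $G$ into a lattice. By Agol \cite{Ago} and Wise \cite{Wis}, this lattice has a subgroup of finite index of the form $\pi_1(M)$, with $M$ fibered. So $h\rho h^{-1}$ maps some normal subgroup $\pi_1S'$ of finite index in $\Gamma_g$ into $\pi_1(M)$. Composing developing maps with $h$ identifies $\PP(\rho|_{\pi_1S'})$ with the set described by Theorem~\ref{t:fibered}.

To see that $\PP(\rho)$ injects into $\PP(\rho|_{\pi_1S'})$, suppose that $D_1=D_2\circ F$, where $D_1,D_2$ are $\rho$-equivariant and $F$ is a $\pi_1S'$-equivariant homeomorphism. For $\gamma\in\Gamma_g$, the map $F^{-1}\gamma^{-1}F\gamma$ preserves $D_1$ and commutes with $\pi_1S'$. For the complex structure defined by $D_1$, it is an automorphism of a disc that centralizes a cocompact Fuchsian group. It is therefore the identity, and $F$ is $\Gamma_g$-equivariant.\qed

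\end{document}
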